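\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Stability of linearly unstable peakons]{\bf Stability of linearly unstable peakons and the global attractor of the reduced Ostrovsky equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The peaked periodic wave of the reduced Ostrovsky equation is known to be linearly unstable in $L^2$. We prove that it is orbitally stable in every $L^p$ and attracts an open set of data, although every nontrivial Lipschitz perturbation grows to order one in the slope. These results rest on a sharp estimate: at time $t$, every entropy solution is within $1/(2t)$ of the compact set $\{3u_{xx}\le 1\}$. We also identify an attracting set for the periodic Degasperis--Procesi equation and prove that its peakons are stable with no sign condition on the momentum.
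\end{abstract}

\maketitle

\section{Introduction}

The reduced Ostrovsky equation \cite{H,O}
\begin{equation}\label{rO}
u_t+uu_x=\partial_x^{-1}u,\qquad x\in\T:=\mathbb{R}/\mathbb{Z},
\end{equation}
describes long waves in a rotating fluid. We pose it in the space $X$ of $L^1$ functions with zero mean, and $\partial_x^{-1}u$ is the primitive of $u$ in $X$. Any other period $L$ is reached by the scaling $u\mapsto L^2u(Lt,x/L)$. Define two periodic functions by
\[
\varphi(x)=\frac16\Big(x^2-x+\frac16\Big),\qquad S(x)=3\varphi'(x)=x-\frac12,\qquad 0<x<1,
\]
with $\varphi$ continuous and $S(0):=0$. Then $\partial_x^{-1}u=-S*u$, and $1-3\varphi''$ is the Dirac mass at the origin. The function $\varphi(x-ct)$ with $c:=\varphi(0)=\frac1{36}$ solves (\ref{rO}). This {\em peaked wave} is the highest member of the family of periodic traveling waves.

Smooth solutions of (\ref{rO}) can break \cite{Boyd,H,LPS}. Grimshaw, Helfrich and Johnson \cite{GHJ} singled out the condition $1-3u_0''>0$ and argued, with numerical support, that waves break if $1-3u_0''$ changes sign. Global existence on the line under this condition was proven in \cite{GrP}. After breaking one works with {\em entropy solutions}, that is, locally bounded functions $u\in C([0,\infty),L^1)$ with
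\begin{equation}\label{entropy}
\eta(u)_t+q(u)_x\le\eta'(u)P,\qquad q'(u)=u\eta'(u),
\end{equation}
for every convex $\eta\in C^2$, where $P=\partial_x^{-1}u$. They exist for bounded data \cite{CRR}, and Section 2 gives another construction. For two solutions with sources $P$ and $\tilde P$, Kruzhkov's inequality \cite{Kr} reads
\begin{equation}\label{Kruzhkov}
\|u(t)-\tilde u(t)\|_{L^1}\le\|u_0-\tilde u_0\|_{L^1}+\int_0^t\|P-\tilde P\|_{L^1}dt'.
\end{equation}
Since $\|S\|_{L^1}=\frac14$, the flow of (\ref{rO}) is Lipschitz in $L^1$ with constant $e^{t/4}$. We extend it to $X$ by continuity, and $u(t)$ always denotes the resulting solution. A one-sided bound on $u_x$, with a constant that depends on the data and on the time interval, was obtained in \cite{CdR}.

Smooth traveling waves of (\ref{rO}) are spectrally stable \cite{GP0}, and their orbital stability under smooth perturbations was studied in \cite{JP}. For the peaked wave, Geyer and Pelinovsky found exponentially growing solutions of the linearized equation \cite{GP1} and computed its spectrum. For unit period, their result is as follows.

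\begin{theorem}\cite{GP2}\label{th-GP}
The operator $v\mapsto\partial_x[(c-\varphi)v]+\partial_x^{-1}v$, on its maximal domain in $X\cap L^2$, has spectrum $\{\lambda\in\mathbb{C}:|{\rm Re}\,\lambda|\le\frac1{12}\}$.
\end{theorem}

For the Camassa--Holm equation, Natali and Pelinovsky \cite{NP} showed that the linear instability of peakons gives nonlinear growth of the slope, while the peakons are orbitally stable in $H^1$ by \cite{CS}. They closed their paper with the open problem of nonlinear instability of the peaked wave of (\ref{rO}). Growth of the slope has since been proven in another local model \cite{NPW}. To our knowledge, nonlinear stability of the peaked wave of (\ref{rO}) has not been decided in any norm. In $L^2$, the obstacle is that perturbations form shocks, which destroy the conservation laws and keep dissipating energy on the circle.

Our aim is to settle this problem by finding the long-time behavior of all solutions. The central object is the set
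\begin{align*}
\K&:=\{k\in X:\ 1-3k''\ge0\}\\
&\phantom{:}=\{\varphi*\mu:\ \mu\text{ is a probability measure on }\T\}.
\end{align*}
We call $\mu=1-3k''$ the {\em momentum} of $k$. Elements of $\K$ satisfy $|k'|\le\frac16$, so $\K$ is compact in $C(\T)$. It is the closed convex hull of the translates of $\varphi$. Write $Q(u):=\|u\|_{L^2}^2$. Our first result says that $\K$ is the global attractor.

\begin{theorem}\label{th-attr}
For every $u_0\in X$ and every $t>0$, there is $k\in\K$ such that
\begin{equation}\label{main}
\partial_x\big(u(t)-k\big)\le\frac1t,\qquad \|u(t)-k\|_{L^\infty}\le\frac1{2t}.
\end{equation}
Moreover,
\begin{equation}\label{loss}
0\le Q(u(t))-Q(u(t'))\le\frac1{12t^2},\qquad t'\ge t.
\end{equation}
None of the three constants can be lowered. The flow maps $\K$ bijectively onto itself.
\end{theorem}

With $k=0$, (\ref{main}) is the classical Oleinik estimate for the Burgers equation. Rotation thus replaces the attractor $\{0\}$ by $\K$ and leaves the constants unchanged. In particular, $\limsup_{t\to\infty}\|u(t)\|_{L^p}\le\|\varphi\|_{L^p}$ for every solution.

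The second result gives the exact breaking criterion. It also answers the question of \cite{NP} in the norm used there.

\begin{theorem}\label{th-slope}
Let $u_0\in X$ be Lipschitz continuous.
\begin{itemize}
\item[(a)] If $u_0\notin\K$, then $\inf_xu_x(t,x)\to-\infty$ as $t\nearrow T$ for some
$T\le[2\dist_{L^\infty}(u_0,\K)]^{-1}$.
\item[(b)] If $u_0\in\K$, then $|u_x|\le\frac16$ for all times. Unless $u_0$ is a translate of $\varphi$,
\[
\limsup_{t\to\infty}\ \inf_{\xi\in\T}\|u_x(t)-\varphi'(\cdot-\xi)\|_{L^\infty}\ge\frac1{12}.
\]
\end{itemize}
\end{theorem}

Both cases occur arbitrarily close to $\varphi$, for instance for $u_0=(1\pm\varepsilon)\varphi$. In the norm of Theorem \ref{th-GP}, however, the expected instability is false. For $k\in\K$ with momentum $\mu$ and $j\ge1$, set
\begin{equation}\label{aj}
a_j(k):=\int_{0\le x_1<\dots<x_j<1}\ \prod_{i=1}^j(x_{i+1}-x_i)^2\,d\mu(x_1)\cdots d\mu(x_j),
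\end{equation}
where $x_{j+1}:=x_1+1$. These numbers encode the Floquet spectrum of the Lax operator of (\ref{rO}). An {\em isospectral set} is a nonempty joint level set of all $a_j$ in $\K$.

\begin{theorem}\label{th-stab}
Let $1\le p\le\infty$.
\begin{itemize}
\item[(a)] For every $u_0\in X$, there is an isospectral set $\mathcal I(u_0)$ such that $\dist_{L^\infty}(u(t),\mathcal I(u_0))\to0$ as $t\to\infty$.
\item[(b)] For every isospectral set $\mathcal I$ and every $\varepsilon>0$, there is $\delta>0$ such that $u_0\in X$ and $\dist_{L^p}(u_0,\mathcal I)<\delta$ imply $\dist_{L^p}(u(t),\mathcal I)<\varepsilon$ for all $t\ge0$.
\item[(c)] For every $N\ge1$, the translates of $\varphi_N(x):=N^{-2}\varphi(Nx)$ form an isospectral set.
\end{itemize}
\end{theorem}

By (b), (c) and scaling, {\em the peaked wave is orbitally stable in $L^p$ under perturbations whose period is any multiple of its own}. The next theorem shows that peaks are also what breaking typically leaves behind. Let $\mathcal B$ be the set of $u_0\in X$ such that $\|u(t)-\varphi(\cdot-ct-x_*)\|_{L^\infty}=O(1/t)$ for some $x_*\in\T$.

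\begin{theorem}\label{th-basin}
The interior of $\mathcal B$ in $X$ contains
\begin{itemize}
\item[(a)] $\varphi+sS$ for every $s>0$;
\item[(b)] $\Lambda v_0$ for all large $\Lambda$, whenever $v_0\in X$ and $\partial_x^{-1}v_0$ attains its minimum at only one point of $\T$.
\end{itemize}
Furthermore, for $u_0$ in a dense $G_\delta$ subset of $X$, every element of $\mathcal I(u_0)$ has purely singular momentum.
\end{theorem}

For example, every sine wave of large amplitude and unit period converges to the peaked wave.

The method also applies to the Degasperis--Procesi (DP) equation, another model proposed for study in \cite{NP}:
\begin{equation}\label{DP}
u_t+uu_x+\tfrac32G'*u^2=0,\qquad x\in\mathbb{R}/L\mathbb{Z}.
\end{equation}
Here $G(x)=\cosh(x-\frac L2)/(2\sinh\frac L2)$, $0\le x\le L$, is the periodic Green function of $1-\partial_x^2$, and the peakons have profiles $MG$ with $M\in\mathbb{R}$. On the line, stability of DP peakons was proven under sign conditions on $u-u_{xx}$ \cite{KM,LL,Mo}. Periodic entropy solutions were constructed in \cite{CK}, which also takes up their long-time behavior. Let $\K_M$ be the set of functions $MG*\mu$, where $\mu$ is a probability measure.

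\begin{theorem}\label{th-DP}
For every $L>0$, there is $C$ such that every entropy solution of (\ref{DP}) with $u_0\in L^\infty$ and $M=\int u_0\,dx$ satisfies
\[
\dist_{L^\infty}(u(t),\K_M)\le C/t,\qquad t>0.
\]
For every $M_0\in\mathbb{R}$ and $\varepsilon>0$, there is $\delta>0$ such that $\|u_0-M_0G\|_{L^2}<\delta$ implies $\inf_\xi\|u(t)-M_0G(\cdot-\xi)\|_{L^2}<\varepsilon$ for all $t\ge0$.
\end{theorem}

The proofs use exact solutions with finitely many peaks, each carrying a shock. Such shockpeakons were discovered by Lundmark \cite{Lu} for the DP equation, and their piecewise parabolic version appears in \cite{LMT}. We let them merge like sticky particles \cite{BG}. Two observations appear to be new. First, shockpeakons whose peaks all have {\em positive} mass are dense in $X$. Second, on these solutions the quantity $\sum(\text{jump})^2/\text{mass}$ obeys a closed differential inequality and does not increase in collisions.

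Section 2 develops these observations and proves Theorem \ref{th-attr}. Theorems \ref{th-slope}, \ref{th-stab}, \ref{th-basin} and \ref{th-DP} are proven in Sections 3, 4, 5 and 6, respectively. Section 7 lists the questions we leave open.

\section{Evolution of peaks with shocks}

Consider functions of the form
\begin{equation}\label{ansatz}
u=\sum_{j}\big[m_j\varphi(x-x_j)+s_jS(x-x_j)\big],\qquad m_j,s_j>0,\quad\sum_jm_j=1,
\end{equation}
with finitely many distinct points $x_j\in\T$. We refer to $(x_j,m_j,s_j)$ as a {\em particle} with mass $m_j$ and jump $s_j$. We have $u_x=w-\sum_js_j\delta_{x_j}$, where
\begin{equation}\label{w}
w:=\sigma+\frac13\sum_jm_jS(x-x_j),\qquad\sigma:=\sum_js_j,\qquad|w-\sigma|\le\frac16.
\end{equation}
Put $u_j:=u(x_j)$ and $w_j:=w(x_j)$. Since $S(0)=0$, the left and right limits at $x_j$ are $u_j^\mp=u_j\pm\frac12s_j$ and $w_j^\mp=w_j\pm\frac16m_j$. The particles move by
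\begin{equation}\label{ODE}
\dot x_j=u_j,\qquad\dot s_j=-w_js_j,\qquad\dot m_j=2s_j-2w_jm_j.
\end{equation}
When particles meet, we replace them by one particle and add their masses and their jumps. This does not change $u$.

\begin{lemma}\label{lem-decay}
This evolution is global and preserves the constraints in (\ref{ansatz}). If $E:=\sum_js_j^2/m_j$ and $t_0:=E(0)^{-1/2}$, then
\begin{equation}\label{decay}
\sigma(t)^2\le E(t)\le(t+t_0)^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
For a fixed cyclic order of the points, (\ref{ODE}) is a polynomial system that preserves $s_j>0$ and $m_j>0$. Since $S$ is odd, $\frac d{dt}\sum m_j=2\sigma(1-\sum m_j)$, so $\sum m_j=1$ persists. The terms with $w_j$ cancel in $\dot E$, and Jensen's inequality gives
\[
\dot E=-2\sum_jm_j\Big(\frac{s_j}{m_j}\Big)^3\le-2E^{3/2}.
\]
By the Cauchy--Schwarz inequality, $\sigma^2\le E$ and $E$ does not increase when particles merge. This proves (\ref{decay}). All $m_j$ and $s_j$ are therefore bounded, so the solution extends up to each collision. Each collision lowers the number of particles.
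\end{proof}

\begin{lemma}\label{lem-sol}
The function (\ref{ansatz}) is an entropy solution of (\ref{rO}), and $\frac d{dt}Q(u)=-\frac16\sum_js_j^3$ between collisions.
\end{lemma}

\begin{proof}
The function $u$ is continuous in time with values in $L^1$, so it is enough to work between collisions. Let $R:=u_t+(u^2/2)_x-P$. The equation $\dot x_j=u_j$ is the Rankine--Hugoniot condition, so $R$ has no atoms. Between particles we have $w_x=\frac13$, hence
\[
R_x=w_t+w^2-\tfrac23u,\qquad R_{xx}=0.
\]
At $x_j$ we have $u_t^\pm=\dot u_j^\pm-u_jw_j^\pm$ and $w_t^\pm=\dot w_j^\pm-\frac13u_j$. Therefore
\[
R^--R^+=\dot s_j+w_js_j=0,\qquad R_x^--R_x^+=\tfrac13(\dot m_j+2w_jm_j-2s_j)=0.
\]
Thus $R_{xx}=0$ on $\T$. As $R$ has zero mean, $R=0$. For $\eta\in C^2$, the chain rule between particles now gives
\begin{equation}\label{prod}
\eta(u)_t+q(u)_x-\eta'(u)P=-\frac12\sum_j\delta_{x_j}\int_{u_j^+}^{u_j^-}\eta''(v)(u_j^--v)(v-u_j^+)\,dv.
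\end{equation}
This implies (\ref{entropy}). Taking $\eta=u^2$ and using $\int uP\,dx=0$ gives the formula for $Q$.
\end{proof}

We call these solutions {\em particle solutions}. Despite the sign constraints, they approximate every solution.

\begin{lemma}\label{lem-dense}
Every $u_0\in X\cap C^1$ is a uniform limit of functions (\ref{ansatz}). Every $u_0\in\K$ is a uniform limit of such functions with $E\to0$.
\end{lemma}

\begin{proof}
For $u_0\in C^1$, fix $K>\max u_0'$ and take
\[
x_j=\frac jN,\qquad m_j=\frac1N,\qquad s_j=\int_{x_{j-1}}^{x_j}(K-u_0')\,dx,\qquad 1\le j\le N.
\]
Then $\sum m_j\varphi(x-x_j)=\varphi_N\to0$. The function $\sum s_jS(x-x_j)-u_0$ has zero mean and derivative $(K-u_0')dx-\sum s_j\delta_{x_j}$. On each cell $(x_{j-1},x_j]$, this measure has zero mass and variation $O(1/N)$. So the function is $O(1/N)$.

For $u_0=\varphi*\mu$, approximate $\mu$ weakly by finitely many atoms and take the $s_j$ very small.
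\end{proof}

\begin{proof}[Proof of Theorem \ref{th-attr}]
Approximate $u_0$ in $L^1$ by functions (\ref{ansatz}) and fix $t>0$. The particle solutions converge to $u(t)$ in $L^1$, and they are uniformly bounded by (\ref{decay}). Weak compactness of measures gives
\[
u(t)=\varphi*\mu+S*\nu,\qquad\mu,\nu\ge0,\quad\mu(\T)=1,\quad\nu(\T)\le1/t.
\]
Since $S'\le1$ and $|S|\le\frac12$, we obtain (\ref{main}) with $k=\varphi*\mu$. Integrating $\frac16\sum s_j^3\le\frac16t^{-3}$ and passing to the limit yields (\ref{loss}).

A single particle gives the solution
\begin{equation}\label{one}
\varphi(x-ct)+\frac{S(x-ct)}{t+t_0}.
\end{equation}
Its jump is $(t+t_0)^{-1}$, and its energy is $Q(\varphi)+\frac1{12}(t+t_0)^{-2}$. Elements of $\K$ are continuous, so letting $t_0\to0$ shows that all three constants are optimal.

If $u_0\in\K$, we may choose the approximations with $t_0\to\infty$. Hence $u(t)\in\K$ for all $t$, and $u$ is Lipschitz in $(t,x)$. The reversal $u(T-t,-x)$ of a Lipschitz solution is a Lipschitz solution, and so an entropy solution. The time-$T$ map followed by the reflection $x\mapsto-x$ is therefore an involution of $\K$.
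\end{proof}

\begin{remark}
By (\ref{main}), a solution defined for all negative times lies in $\K$. In particular, no time-periodic entropy solution has a shock.
\end{remark}

\section{Nonlinear instability of the slope}

We first describe how momentum moves in a solution without shocks.

\begin{lemma}\label{lem-transport}
Let $u(t)=\varphi*\mu_t$ be a solution in $\K$, and let $\alpha<\beta<\alpha+1$ be characteristics, that is, solutions of $\dot x=u(t,x)$. Then $\mu_t(\{\alpha(t)\})$ is continuous in $t$, and
\begin{equation}\label{transport}
\frac d{dt}\mu_t\big((\alpha,\beta)\big)=-2\int_{(\alpha,\beta)}w\,d\mu_t,
\end{equation}
where $w$ is the mean of the one-sided derivatives $u_x^\pm$.
\end{lemma}

\begin{proof}
Characteristics satisfy $\ddot x=P(t,x)$. Hence $D:=\beta-\alpha$ satisfies $\ddot D=\int_\alpha^\beta u\,dx$, and the difference quotient $g:=\dot D/D$ satisfies
\[
\dot g=\frac1D\int_\alpha^\beta u\,dx-g^2.
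\]
Letting one characteristic tend to the other, we find $\frac d{dt}u_x^\pm=u-(u_x^\pm)^2$ along every characteristic. The first claim follows, since $\mu_t(\{\alpha\})=3(u_x^--u_x^+)(\alpha)$.

Next, $\mu_t((\alpha,\beta))=D-3u_x^-(\beta)+3u_x^+(\alpha)$ has derivative
\[
-2\dot D+3u_x^-(\beta)^2-3u_x^+(\alpha)^2=-2\int_{(\alpha,\beta)}w\,(dx-3\,du_x),
\]
by the chain rule for functions of bounded variation. This is (\ref{transport}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-slope}]
By the method of characteristics, the solution is Lipschitz on a maximal interval $[0,T)$, and $\|u_x(t)\|_{L^\infty}\to\infty$ as $t\nearrow T$ if $T<\infty$. By (\ref{main}), $u_x\le\frac1t+\frac16$, so the slope can only blow up from below. For $0<T'<T$, apply (\ref{main}) to $u(T'-t,-x)$ at time $T'$. This gives $\dist_{L^\infty}(u_0,\K)\le1/(2T')$ and proves (a).

Let $u_0\in\K$, so that $u(t)\in\K$ and $|u_x|\le\frac16$. Suppose that for some $\kappa<\frac1{12}$ and all $t\ge t_1$, there is $\xi(t)$ with
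\[
\|u_x(t)-\varphi'(\cdot-\xi(t))\|_{L^\infty}\le\kappa.
\]
Then $\mu_t$ has an atom of mass at least $1-6\kappa>\frac12$ at $\xi(t)$, and its other atoms have mass at most $6\kappa<\frac12$. By the continuity in Lemma \ref{lem-transport}, $\xi$ is a characteristic. Any other characteristic $\xi+y$ with $0<y<1$ satisfies
\[
\dot y\le-\tfrac16y(1-y)+\kappa\min(y,1-y)\le-\big(\tfrac16-2\kappa\big)y(1-y),
\]
so $y\to0$. On $(\xi,\xi+\frac14)$ we have $w\le\kappa-\frac1{12}<0$. By (\ref{transport}), the mass of $(\xi,\xi+y)$ either vanishes identically or grows exponentially. It is bounded by one, so it vanishes for every $y$. Thus $u(t_1)$ is a translate of $\varphi$. The flow is injective on $\K$, so $u_0$ is a translate as well.
\end{proof}

\begin{remark}
The constant in (b) is optimal, since $\varphi_2$ is a traveling wave and $|\varphi_2'-\varphi'|=\frac1{12}$.
\end{remark}

\section{Orbital stability}

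Equation (\ref{rO}) has a Lax pair whose spatial part is $\psi'''=\frac\lambda3(1-3u'')\psi$; see \cite{HW}. We write it in a gauge that contains no derivatives of $u$. Let $e_{ij}$ be the $3\times3$ matrix units, let $\Gamma:=e_{21}-e_{32}$, and set $z:=\lambda u$. Define
\[
A(u):=e^{z\Gamma}\Big(e_{12}+e_{23}+\frac\lambda3e_{31}\Big)e^{-z\Gamma}
=\begin{pmatrix}-z&1&0\\-\frac32z^2&2z&1\\z^3+\frac\lambda3&-\frac32z^2&-z\end{pmatrix}.
\]
For $u\in L^\infty$, let $\mathcal M(x)$ be the transfer matrix of $Y_x=A(u)Y$ from $x$ to $x+1$. Its trace does not depend on $x$ and is entire in $\lambda$. We write
\begin{equation}\label{Delta}
\Delta(u,\lambda):=\tr\mathcal M=3+\sum_{j\ge1}a_j(u)\Big(\frac\lambda6\Big)^j.
\end{equation}
By Gronwall's inequality, each $a_j$ is continuous in the $L^1$ norm on bounded subsets of $L^\infty$.

\begin{lemma}\label{lem-coeff}
On $\K$, the definitions (\ref{aj}) and (\ref{Delta}) agree.
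\end{lemma}

\begin{proof}
For smooth $k$, solutions of $Y_x=A(k)Y$ have the form
\[
Y=e^{\lambda k\Gamma}(\psi,\psi',\psi''+\lambda k'\psi)^T,\qquad\psi'''=\tfrac\lambda3\mu\psi.
\]
So $\Delta$ is the trace of the monodromy of the system with matrix $e_{12}+e_{23}+\frac\lambda3\mu e_{31}$. Expand it by repeated variation of constants. The $(1,3)$ entry of $e^{\ell(e_{12}+e_{23})}$ is $\ell^2/2$, and cyclicity of the trace gives (\ref{aj}). Both definitions are continuous under weak convergence of $\mu$, which proves the general case.
\end{proof}

The next lemma shows that shocks change the spectrum by at most a multiple of the energy they dissipate.

\begin{lemma}\label{lem-spectrum}
For every $u_0\in X$, the limit $a_j^\infty(u_0):=\lim_{t\to\infty}a_j(u(t))$ exists, and
\begin{equation}\label{arate}
|a_j(u(t))-a_j^\infty(u_0)|\le C_jt^{-2},\qquad t\ge1,
\end{equation}
with $C_j$ independent of $u_0$. The function $a_j^\infty$ is continuous on $X$. If $u_0\in\K$, then $a_j(u(t))$ is constant.
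\end{lemma}

\begin{proof}
Let $|\lambda|=1$, and let primes denote derivatives in $u$. Then
\[
A'=\lambda[\Gamma,A],\qquad[A,e_{31}]=\Gamma,\qquad(A^2)'=\lambda A-\lambda^2e_{31}.
\]
Since $e_{31}$ commutes with $\Gamma$, the last two identities need only be checked at $u=0$. It follows that $F:=uA-\lambda^{-1}A^2-\lambda ue_{31}$ satisfies $F'=uA'$. Thus the entries of $A$ and $F$ are pairs $(\eta,q)$ to which (\ref{prod}) applies. Set $B:=\lambda P\Gamma-F$. Since $A$ is cubic in $u$, a particle solution satisfies
\[
A_t-B_x+[A,B]=A_t+F_x-PA'=-\frac1{12}\sum_is_i^3A''(u_i)\,\delta_{x_i}.
\]
Between collisions, variation of constants gives $\dot\Delta=\int_\T\tr(\mathcal MA_t)$, where the atoms of $A_t$ account for the moving discontinuities. The matrix $\mathcal M$ is continuous and periodic, with $\mathcal M_x=[A,\mathcal M]$. Hence $\tr(\mathcal M(B_x-[A,B]))=\partial_x\tr(\mathcal MB)$, and
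\[
\dot\Delta=-\frac1{12}\sum_is_i^3\tr\big(\mathcal M(x_i)A''(u_i)\big).
\]
When $t+t_0\ge1$, we have $|u|\le1$, so $|\dot\Delta|\le C(t+t_0)^{-3}$ by (\ref{decay}). We integrate in time, use Cauchy's formula in $\lambda$, and approximate by Lemma \ref{lem-dense}. This gives (\ref{arate}), and for $u_0\in\K$ the limit $t_0\to\infty$ gives conservation. By (\ref{arate}), $a_j^\infty$ is a uniform limit of continuous functions on $X$.
\end{proof}

On bounded time intervals we use the relative entropy estimate of Dafermos and DiPerna \cite{Da}.

\begin{lemma}\label{lem-ws}
If $k(t)$ is a solution in $\K$ and $1\le p\le\infty$, then
\[
\|u(t)-k(t)\|_{L^p}\le e^{t/2}\|u_0-k(0)\|_{L^p}.
\]
\end{lemma}

\begin{proof}
Let $u$ be a particle solution, $v:=u-k$, and $1<p<\infty$. Between particles, $v_t+vv_x+(kv)_x=\partial_x^{-1}v$. As $k$ is continuous, each shock contributes to $\frac d{dt}\int|v|^pdx$ a nonpositive term of the form in (\ref{prod}). Hence
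\[
\frac d{dt}\int|v|^pdx\le-(p-1)\int k_x|v|^pdx+p\int|v|^{p-1}|S*v|\,dx\le\frac p2\int|v|^pdx.
\]
General data follow by approximation in $L^p$. The case $p=\infty$ is the limit $p\to\infty$, and $p=1$ follows from (\ref{Kruzhkov}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-stab}]
By (\ref{main}), every sequence $u(t_n)$ with $t_n\to\infty$ has a subsequence that converges in $L^\infty$ to some $k\in\K$. By Lemma \ref{lem-spectrum}, $a_j(k)=a_j^\infty(u_0)$ for all $j$. This proves (a).

Suppose (b) fails. Since $\mathcal I$ is compact, there are data $u_0^n\to k_0\in\mathcal I$ in $L^p$ and times $t_n$ with $\dist_{L^p}(u^n(t_n),\mathcal I)\ge\varepsilon$. The solution starting at $k_0$ stays in $\mathcal I$, so $t_n\to\infty$ by Lemma \ref{lem-ws}. By (\ref{main}), a subsequence of $u^n(t_n)$ converges in $L^\infty$ to some $k\in\K$. By Lemma \ref{lem-spectrum},
\[
a_j(k)=\lim_{n\to\infty}a_j^\infty(u_0^n)=a_j^\infty(k_0)=a_j(k_0).
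\]
Hence $k\in\mathcal I$, a contradiction.

For (c), note that $a_{N+1}(\varphi_N)=0$ and $a_N(\varphi_N)=N^{-3N}$. If $k\in\K$ has the same two values, then by (\ref{aj}) its momentum consists of exactly $N$ atoms. Their masses $m_i$ and gaps $\ell_i$ satisfy
\[
\sum m_i=\sum\ell_i=1,\qquad\prod m_i\ell_i^2=N^{-3N}.
\]
The inequality between arithmetic and geometric means forces $m_i=\ell_i=1/N$.
\end{proof}

\section{Convergence to the peaked wave}

Near the solution (\ref{one}), a small particle is either absorbed by the main shock or spends most of its time just behind the crest, where it decays. We turn this into estimates that do not depend on the number of particles. Throughout this section, $C$ denotes an absolute constant.

\begin{lemma}\label{lem-stray}
Let $r(t)\in(0,1]$ and $\xi(t)$ be Lipschitz on $[t_1,t_2]$. Consider a family of particles with $y_j:=x_j-\xi\in(0,1)$, whose members may merge with each other or drop out, but which receives nothing from outside. Assume that, between collisions,
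\begin{gather*}
\dot y_j\le-\tfrac16y_j(1-y_j)+r\big(y_j-\tfrac12\big)+\tfrac r{200},\\
\dot r\le-r^2+\tfrac r{200},\qquad w_j\ge\tfrac13\big(y_j-\tfrac12\big)+r-\tfrac r{200}.
\end{gather*}
Then the sum $Z:=\sum(m_j+s_j)$ over the family satisfies
\[
Z(t)\le Cr(t)^{-4}e^{-(t-t_1)/7}Z(t_1).
\]
\end{lemma}

\begin{proof}
Put $z_j:=y_j+3r\in[3r,4]$. The assumptions give
\[
\dot z_j\le-\tfrac16z_j(1-y_j)+\tfrac12rz_j-\tfrac92r^2+\tfrac r{50},
\]
and therefore
\[
\frac{2\dot z_j}{z_j}-w_j\le-\frac16+\frac1{75}+\frac1{200}\le-\frac17.
\]
By (\ref{ODE}), the sums $V_1:=\sum s_jz_j^2$ and $V_2:=\sum m_jz_j^4$ satisfy
\[
\dot V_1\le-\tfrac17V_1,\qquad\dot V_2\le-\tfrac27V_2+32V_1,
\]
and they have no upward jumps. Thus $V_1+V_2\le Ce^{-(t-t_1)/7}Z(t_1)$, and $z_j\ge3r$ gives the claim.
\end{proof}

\begin{lemma}\label{lem-absorb}
There is $\varepsilon_*>0$ with the following property. Give one particle the index $0$, follow it through collisions, and let $Z:=\sum_{j\ne0}(m_j+s_j)$. If $Z(t_1)\le\varepsilon_*\sigma(t_1)^6$ at some $t_1\ge1$, then there is $x_*$ such that
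\begin{equation}\label{conv}
\|u(t)-\varphi(\cdot-ct-x_*)\|_{L^\infty}\le\frac1{2t}+Ce^{-(t-t_1)/8},\qquad t\ge t_1.
\end{equation}
\end{lemma}

\begin{proof}
For $t\ge1$ we have $\sigma\le1$. By (\ref{ansatz}) and (\ref{w}), at every point
\begin{equation}\label{near}
\begin{gathered}
|u-\varphi(x-x_0)-\sigma S(x-x_0)|\le Z,\\
|w-\sigma-\tfrac13S(x-x_0)|\le Z.
\end{gathered}
\end{equation}
By (\ref{ODE}), we also have $|\dot\sigma+\sigma^2|\le\frac16\sum_{i\ne j}m_is_j\le Z$. As long as $Z\le\sigma^2/400$, Lemma \ref{lem-stray} applies with $\xi=x_0$ and $r=\sigma$, and $\frac d{dt}\sigma^{-1}\le2$. With $\tau:=t-t_1$, this gives $\sigma\ge\sigma(t_1)/(1+2\tau)$ and
\[
Z/\sigma^2\le C\varepsilon_*(1+2\tau)^6e^{-\tau/7}.
\]
For small $\varepsilon_*$, the condition $Z\le\sigma^2/400$ therefore persists forever, and $Z\le Ce^{-\tau/8}$. Since $|\dot x_0-c|\le Z$, the bound (\ref{conv}) follows from (\ref{near}).
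\end{proof}

\begin{lemma}\label{lem-merge}
Suppose that at time $t_1>0$, the particles in an arc of length $d_1\le\frac12$ have total jump $\Sigma_1$. Put $\Omega:=\frac1{t_1}+\frac16$. If $\Omega d_1/\Sigma_1\le\frac18$, then they merge into one particle within time $4d_1/\Sigma_1$. At that moment its jump is at least $\Sigma_1e^{-4\Omega d_1/\Sigma_1}$.
\end{lemma}

\begin{proof}
Let $d(t)$ be the distance from the first of these particles to the last, and let $\Sigma(t)$ be the total jump on the closed arc between them. Since $w\le\Omega$, we have $\dot d\le\Omega d-\frac12\Sigma$ and $\dot\Sigma\ge-\Omega\Sigma$ while $0<d<1$. Collisions can only increase $\Sigma$. Hence
\[
\frac d{dt}\frac d\Sigma\le2\Omega\frac d\Sigma-\frac12\le-\frac14.
\]
During the stated time, $d\le e^{1/2}d_1<1$. Both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-basin}]
For (a) and (b), we show that all particle solutions with data in a neighborhood of the given function satisfy the hypothesis of Lemma \ref{lem-absorb} at uniformly bounded times. By Lemma \ref{lem-dense}, the bound (\ref{conv}) then passes to all data in that neighborhood, for large $t$.

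\smallskip
{\em Part} (a). Let $\bar u$ be the solution (\ref{one}) with $t_0=1/s$. Put $r(t):=1/(t+t_0)$ and $y:=x-ct$. We choose $T$ large, then $\rho>0$ small, and then the neighborhood. Below, $o(1)$ tends to zero as the neighborhood shrinks.

For $1\le t\le T$, we have $u_x\le\frac76$ and $\|u-\bar u\|_{L^1}=o(1)$. Hence $u=\bar u+o(1)$ uniformly for $\frac\rho2\le y\le1-\frac\rho2$. If $\rho$ is small compared with $r(T)$, the velocity $u-c$ at $y=\pm\rho$ points into the arc $|y|\le\rho$. So no particle leaves this arc.

For a particle outside the arc, the inequalities $u_x\le w$ and $w_x\le\frac13$ give
\[
u(x_j+\ell)-u_j^+\le\ell w_j+\tfrac16\ell^2,\qquad\ell:=\rho/2.
\]
For $\bar u$ the same relation is an equality, so $w_j\ge\frac13(y_j-\frac12)+r-o(1)$. Thus Lemma \ref{lem-stray} applies on $[1,T]$ to the particles outside the arc, with $\xi=ct$. Their sum $\sum(m_j+s_j)$ is at most $2$ at time $1$, and so at most $Cr(T)^{-4}e^{-T/7}$ at time $T$.

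Since $w\ge-\frac16$ and $u$ drops by $r(1-2\rho)+o(1)$ across the arc, the particles in the arc at time $T$ have total jump at least $r(T)/2$. For small $\rho$, Lemma \ref{lem-merge} merges them at a time $T_1\le T+1$ into a particle with $s_0\ge r(T)/4$. Meanwhile $\frac d{dt}(m_j+s_j)\le3(m_j+s_j)$ for the others. Hence
\[
Z(T_1)\le Cr(T)^{-4}e^{-T/7}\le\varepsilon_*(r(T)/4)^6\le\varepsilon_*\sigma(T_1)^6,
\]
provided that $T$ was chosen large enough.

\smallskip
{\em Part} (b). Let $v$ be the entropy solution of $v_\tau+vv_x=0$ with datum $v_0$. By the Lax--Oleinik formula \cite{Da}, $\tau v(\tau,x)=x-y$, where $y$ minimizes $\partial_x^{-1}v_0(y)+(x-y)^2/(2\tau)$. Here $|x-y|\le\frac12$, and $y$ tends modulo $1$ to the minimum point of $\partial_x^{-1}v_0$ as $\tau\to\infty$. So $\tau v(\tau)\to S(\cdot-\xi)$ in $L^1$ for some $\xi$.

For $u_0=\Lambda v_0$, the function $\Lambda^{-1}u(\tau/\Lambda)$ solves the Burgers equation with a source of size $O(1/\Lambda)$ in $L^1$. By (\ref{Kruzhkov}), it converges to $v(\tau)$ as $\Lambda\to\infty$. Given a small $\rho$, we choose $\tau$ and then $\Lambda$ so large that $t_1:=\tau/\Lambda\le\frac12$ and
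\[
\|t_1u(t_1)-S(\cdot-\xi)\|_{L^1}<\rho^2.
\]
This inequality also holds for particle solutions with nearby data. On each side of $\xi$, within distance $\rho$, there is then a point where $|t_1u(t_1)-S(\cdot-\xi)|<\rho$. The particles between these two points have total jump at least $(1-5\rho)/t_1$. By Lemma \ref{lem-merge}, they merge before time $1$ into a particle with $\theta:=ts_0\ge1-C\rho$.

By (\ref{decay}), $\theta\le1$ and $m_0\ge s_0^2/E\ge\theta^2$. By (\ref{w}), $w_0\le\frac1t+\frac16(1-m_0)$. Therefore
\[
\dot\theta=\theta\Big(\frac1t-w_0\Big)\ge-\frac13(1-\theta),
\]
and collisions can only increase $\theta$. At time $1$ we get $\sigma\ge\theta\ge1-C\rho$ and $Z\le(1-\theta^2)+(1-\theta)\le C\rho$. Lemma \ref{lem-absorb} applies if $\rho$ is small.

\smallskip
{\em Generic data.} By Lemma \ref{lem-spectrum}, the set
\[
\mathcal G:=\{u_0\in X:\ a_j^\infty(u_0)<j^{-4j}\text{ for infinitely many }j\}
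\]
is a $G_\delta$. Every limit point of a solution with $N$ particles has a momentum supported on at most $N$ points, so $a_j^\infty=0$ for $j>N$. Hence $\mathcal G$ is dense.

Suppose that the momentum of $k\in\K$ is not purely singular. Then it is at least $\gamma\,dx$ on a set of measure $b$, for some $\gamma,b>0$. Cut $\T$ into $2j$ arcs, each meeting this set in measure $b/(2j)$. Restricting the variables in (\ref{aj}) to every second arc gives $a_j(k)\ge\gamma^j(b/2j)^{3j}$. This exceeds $j^{-4j}$ for all large $j$, so $k\notin\mathcal I(u_0)$ when $u_0\in\mathcal G$.
\end{proof}

\begin{remark}
The wave $\varphi$ itself lies on the boundary of $\mathcal B$. Indeed, data with $Q(u_0)<Q(\varphi)$ cannot converge to it.
\end{remark}

\section{The Degasperis--Procesi equation}

In this section, constants depend only on $L$. Entropy solutions of (\ref{DP}) are defined by (\ref{entropy}) with $P=-\Pi_x$, where $\Pi:=\frac32G*u^2$. This class is invariant under $u\mapsto-u(t,-x)$ and under $u\mapsto\Lambda u(\Lambda t,x)$ for $\Lambda>0$. The energy
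\[
H(u):=\int\big(u^2-3u(4-\partial_x^2)^{-1}u\big)dx
\]
is a quadratic form equivalent to $\|u\|_{L^2}^2$. Since $(4-\partial_x^2)^{-1}u_t=\frac13P$, it decreases by exactly the dissipation of the entropy $u^2$. In particular, $P$ stays bounded. Kruzhkov's theory then gives a unique global solution for bounded data, which depends continuously in $L^1$ on data from a bounded subset of $L^\infty$; see \cite{CK}.

We use the Oleinik estimate in the following form. If $P_x\le a^2$ on $[t',t]$, then $u_x(t)\le a+1/(t-t')$ and $u_x(t)\le\max(a,\sup u_x(t'))$. Here we may take $a=2\sup|u|$, because $P_x=\frac32u^2-\Pi$. Combine this, for $t'=t/2$, with the elementary inequality
\[
\|u\|_{L^\infty}^3\le C\|u\|_{L^2}^2(\sup u_x+\|u\|_{L^\infty}).
\]
If $H(u_0)\le1$, then $Y:=\sup_{t\le T}\min(t,1)\|u(t)\|_{L^\infty}$ satisfies $Y^3\le C(1+Y)$ for every $T$. Hence
\begin{equation}\label{smooth}
\|u(t)\|_{L^\infty}+\sup u_x(t)\le C(1+1/t)\qquad\text{if }H(u_0)\le1.
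\end{equation}

The argument of Section 2 works once $u$ has a sign. Put $b:=e^{-L}/(2L)$, so that $G\ge2b$. We say that $u$ is {\em trapped} at time $t_1>0$ if $M\ne0$ and $u/M\ge b$ for $t_1\le t\le t_1+1/(b^2|M|)$.

\begin{lemma}\label{lem-trap}
If $u$ is trapped at $t_1$, then for $t'\ge t>t_1$,
\[
\dist_{L^\infty}(u(t),\K_M)\le\frac C{t-t_1},\qquad H(u(t))-H(u(t'))\le\frac C{(t-t_1)^2}.
\]
\end{lemma}

\begin{proof}
We may assume that $M>0$. With $G'(0):=0$, consider
\begin{align*}
u&=\sum\big[m_jG(x-x_j)+s_jG'(x-x_j)\big],\\
w&=\sum\big[m_jG'(x-x_j)+s_jG(x-x_j)\big].
\end{align*}
Let the particles merge as before and otherwise follow Lundmark's system
\[
\dot x_j=u_j,\qquad\dot s_j=-w_js_j,\qquad\dot m_j=2u_js_j-2w_jm_j.
\]
As in Lemma \ref{lem-sol}, the residual $R$ and its derivative are continuous across the particles, and now $R-R_{xx}=0$ between them. So $R=0$, and for $s_j>0$ we have an entropy solution with $\dot H=-\frac16\sum s_j^3$.

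Choose $K>\sup u_x(t_1)$ and let $\nu:=K\,dx-u_x(t_1)$. Then $u(t_1)=G*u(t_1)+G'*\nu$. Lump the positive measures $u(t_1)dx$ and $\nu$ over $N$ equal cells. This gives particle data with $m_j,s_j>0$ and $\sum m_j=M$. They converge to $u(t_1)$ in $L^1$, with uniform bounds on $|u|$ and $\sup u_x$. The corresponding entropy solutions $u^N$ keep such bounds on finite time intervals and converge to $u$ in $L^1$. It follows that $u^N\ge bM/2$ up to time $t_1+1/(b^2M)$ for large $N$.

While $u^N\ge bM/2$, the masses stay positive and
\[
\dot E=-2\sum u_js_j^3/m_j^2\le-bM^{1/2}E^{3/2}.
\]
Thus the particle solution continues, coincides with $u^N$, and satisfies
\[
\sigma\le(ME)^{1/2}\le\frac2{b(t-t_1)}.
\]
Since $|G'|\le\frac12$, we get $u^N\ge2bM-\frac12\sigma\ge bM$ for $t-t_1\ge1/(b^2M)$. So the lower bound on $u^N$ persists for all time. Both estimates now follow as in the proof of Theorem \ref{th-attr}.
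\end{proof}

The next lemma is a Lipschitz version, for any period, of a Liouville theorem of Brandolese \cite{Br}.

\begin{lemma}\label{lem-sign}
Let $u\not\equiv0$ be a bounded entropy solution of (\ref{DP}) for $t\in\mathbb{R}$, with $H(u)$ constant. Then $u$ is Lipschitz, $M\ne0$, and $u/M\ge2b$.
\end{lemma}

\begin{proof}
The entropy $u^2$ is not dissipated. For $\eta\in C^2$ and large $K$, the functions $Ku^2\pm\eta$ are convex on the range of $u$, so no entropy is dissipated. Hence $u(-t,-x)$ is also an entropy solution, and the Oleinik estimate bounds $u_x$ from both sides.

Let $f:=-u_x-|u|$, and suppose that $\kappa:=\operatorname{ess\,sup}_{t,x}f>0$. If $u(x)>0$, then $u(y)\ge(u(x)+\kappa)e^{x-y}-\kappa$ for $y>x$, as long as the right side is positive. Therefore, at $x$,
\[
\Pi+\Pi_x=\frac32\int_x^\infty e^{x-y}u(y)^2dy\ge\frac{u^3}{2(u+\kappa)}\ge\frac12u^2-\frac12\kappa u.
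\]
Along almost every characteristic, $\dot u=-\Pi_x$ and $\frac d{dt}u_x=\frac32u^2-u_x^2-\Pi$. Where $u>0$ and $f\ge\kappa/4$, we get
\[
\dot f=(u+f)^2-\tfrac32u^2+\Pi+\Pi_x\ge f^2+u\big(2f-\tfrac12\kappa\big)\ge f^2.
\]
By symmetry, $\dot f\ge f^2$ also holds where $u<0$ and $f\ge\kappa/4$. At almost all times when $u=0$, we have $\dot f=f^2+\Pi\ge f^2$. So $f$ blows up along some characteristic, which is impossible.

Thus $u_x\ge-|u|$. By periodicity, $u$ has one sign and $\min|u|\ge e^{-L}\max|u|\ge2b|M|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-DP}]
We claim that there is $T_0$ such that every solution with $H(u_0)\le1$ and $H(u(T_0))\ge\frac14$ is trapped at some $t_1\le T_0$. Otherwise, take a counterexample $u^n$ for $T_0=n^2$. On some subinterval of length $n$, it loses at most $1/n$ of energy. Shift the midpoint of this interval to $t=0$. By (\ref{smooth}), a subsequence converges in $C_{\rm loc}(\mathbb{R},L^1)$ to a solution as in Lemma \ref{lem-sign}. The limit is Lipschitz and $u^n_x\le C$, so the convergence is locally uniform. Hence $u^n$ is trapped at the midpoint for large $n$. This contradiction proves the claim.

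Let $u$ be any solution and $h(t):=H(u(t))^{1/2}$. Fix $t>0$, and suppose that $h(t)>0$ and that $u$ is not trapped at any time up to $t$. Define $\tau_0:=0$ and $\tau_{i+1}:=\tau_i+T_0/h(\tau_i)$. By the claim and scaling, $h(\tau_{i+1})\le\frac12h(\tau_i)$ whenever $\tau_{i+1}\le t$, so the steps at least double. For the last $i$ with $\tau_i\le t$, this gives
\[
t<\tau_{i+1}\le2T_0/h(\tau_i)\le2T_0/h(t).
\]
Thus every solution either is trapped by time $t$ or satisfies $h(t)\le2T_0/t$. In the first case we use Lemma \ref{lem-trap}. In the second, (\ref{smooth}) and scaling give $\|u(2t)\|_{L^\infty}+|M|\le C/t$. After replacing $t$ by $t/2$, we obtain in both cases
\begin{equation}\label{DPbounds}
\dist_{L^\infty}(u(t),\K_M)\le\frac Ct,\qquad H(u(t))-H(u(t'))\le\frac C{t^2},\qquad t'\ge t>0.
\end{equation}

Finally, let $u_0^n\to M_0G$ in $L^2$, and suppose that $u^n(t_n)$ stays away from the translates of $M_0G$ in $L^2$. The peakon $k$ is Lipschitz, and
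\[
\|G'*(u^2-k^2)\|_{L^2}\le C\|u+k\|_{L^2}\|u-k\|_{L^2}.
\]
So the relative entropy estimate with $\eta=u^2$ gives $u^n\to k$ in $L^2$ on bounded time intervals, and $t_n\to\infty$. By (\ref{DPbounds}), a subsequence of $u^n(t_n)$ converges to some $M_0G*\mu\in\K_{M_0}$ with $H(M_0G*\mu)=H(M_0G)$. Since $H$ is strictly convex and translation invariant, this limit is a translate of $M_0G$, a contradiction.
\end{proof}

\section{Conclusion}

The linear instability of Theorem \ref{th-GP} appears in the nonlinear flow as growth of the slope, but it does not drive solutions away from the peaked wave in any $L^p$. The reason is that the energy which shocks can dissipate after time $t$ is at most $1/(12t^2)$, whatever the data.

Three questions remain open here. First, we prove convergence to one isospectral set, but not to one trajectory in it. Second, we have not shown that the isospectral set of a smooth traveling wave consists only of its translates. By Theorem \ref{th-stab}, this would give subharmonic stability of that wave in $L^p$. Third, Theorem \ref{th-basin} suggests that finitely many peaks survive for an open and dense set of data, whereas we obtain only a dense set.

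\end{document}
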